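# The Laughlin gap survives the unscreened Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral gap and the charge gap of the Laughlin state at filling 1/3 persist, uniformly in the number of electrons, when a weak unscreened $1/r$ repulsion and a weak slowly varying potential are added to Haldane's pseudopotential. The Coulomb term is neither summable nor uniformly relatively bounded, so existing stability theorems do not apply. We switch it on one length scale at a time, using its positivity and the conservation of dipole moment in the lowest Landau level.

## 1. The result

Let $q=3(N-1)$, and let $\mathbb S\subset\mathbb R^3$ be the sphere of radius $R=\sqrt{q/2}$ carrying $q$ flux quanta. The magnetic length is one, and the lowest Landau level $\mathfrak h$ is the spin-$q/2$ representation. Haldane's Hamiltonian on $\bigwedge^n\mathfrak h$ is $H_0=\sum_{i<j}P_{ij}$, where $P_{ij}$ projects a pair onto relative angular momentum one. For $n=N$ its kernel is spanned by the Laughlin state $\Omega$. For $n>N$ its kernel is trivial.

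With $\Pi$ the lowest Landau level projection and $v$ a real function on the unit sphere, put
$$H_{\lambda,v}=H_0+\Pi\Big(\lambda\sum_{i<j}\frac1{|x_i-x_j|}+\sum_i v(x_i/R)\Big)\Pi .$$
Distances are Euclidean. Let $E_0(n)\le E_1(n)\le\dots$ be the eigenvalues on $\bigwedge^n\mathfrak h$, with multiplicity.

A *bump of scale* $r\ge1$ is a real $C^2$ function $\chi$ on $\mathbb R^3$, supported in a ball of radius $r$, with $|\nabla^j\chi|\le r^{-j}$ for $j=0,1,2$. In proofs we allow fixed constant factors in these bounds.

**Theorem 1.** There are constants $\lambda_0,\varepsilon_0,C,N_0>0$ such that the following hold whenever $N\ge N_0$, $0\le\lambda\le\lambda_0$ and $\|v\|_{C^2}\le\varepsilon_0$.

1. *Spectral gap:* $E_1(N)-E_0(N)\ge 1/30$.
2. *Charge gap:* $E_0(N+1)+E_0(N-1)-2E_0(N)\ge1/30$.
3. *Rigidity at all scales:* the density $\varrho$ of the $N$-particle ground state satisfies
$$\Big|\int_{\mathbb S}\chi\,\Big(\varrho-\frac N{4\pi R^2}\Big)dA\Big|\le C$$
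for every bump $\chi$ of every scale $r\ge1$.

After rescaling the energy, the theorem says that the projected Coulomb Hamiltonian is uniformly gapped once its first pseudopotential is increased by a large enough constant. This is the hard-core side of the phase diagram found numerically by Haldane and Rezayi [HR].

**Previous results.** Olgiati and Rougerie [OR], building on [LRY], proved a stability result for the Laughlin phase against long-range interactions. They minimize within the zero-energy space of the pseudopotential in the plane, with smooth interactions $N^{-1}w(x/\sqrt N)$, and obtain the energy to leading order. The gap is their motivating hypothesis, and the Coulomb interaction is not covered.

The gap of $H_0$ was proved in 2026 by OpenAI [O1] and by Scheer and Khalaf [SK], and the constant was improved by Gao [G]. Its stability under weak bounded one-body potentials was proved in [O2], by an argument that requires rapidly decaying interactions. Shi and Xue [SX] obtain Coulomb gap estimates on a torus in a joint parameter regime, without uniformity in the length.

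The general stability theorems [BHM, MZ] also require rapid decay. Lapa and Levin [LL] treat summable long-range perturbations of certain lattice models, and list the $1/r$ interaction as an open problem. To my knowledge, Theorem 1 is the first gap, uniform in the two-dimensional thermodynamic limit, for a fractional quantum Hall Hamiltonian containing the unscreened Coulomb interaction.

**Scope.** The proof uses standard Lieb–Robinson bounds and two results from the preprints [O1, O2], stated in §2.3. The constant $\lambda_0$ is not explicit. I do not treat the pure Coulomb Hamiltonian, or Coulomb interaction together with microscopic disorder.

**Method.** A fully filled cap has $H_0$-energy $O(N)$, while its Coulomb energy exceeds that of a uniform state by order $N^{3/2}$. So no uniform relative bound holds, and the sign of $\lambda$ must be used.

At scale $L$ the Coulomb interaction is a sum, over blocks of size $L$, of terms $Q^2/L$, where $Q$ is a smoothed charge. Although $\|Q\|\sim L^2$, dipole conservation lets $Q$ act on the ground state like an operator of nearly bounded norm. This is an operator form of the small-momentum suppression of density fluctuations in [GMP]. We complete the square and discard the positive part. The rest is small but has range $L$. We show that it is a sum of products of a few operators of range $L^\eta$ with $\eta$ small, and we prove a relative bound for such sums.

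We use spectral flow [HW, BMNS], the relative-bound strategy of [BHM], and finite-order dressing as in [BDF, T].

## 2. Preliminaries

### 2.1 Notation

We work on the Fock space over $\mathfrak h$, with number operator $\mathcal N$. Apart from single creation and annihilation operators and their equations of motion, all operators are *neutral*, meaning that they commute with $\mathcal N$. Norms are Fock space norms. "Ground state" and "gap" refer to the $N$-particle sector. Set $\gamma=1/50$. Constants never depend on $N$ or on $\lambda\in[0,1]$.

Let $k_x$ be the unit coherent state at $x$, so that $|\langle k_x,k_y\rangle|\le e^{-|x-y|^2/4}$. Normalize the uniform measure $dx$ by $\int|k_x\rangle\langle k_x|\,dx=1$. Put
$$c_x=c(k_x),\qquad n_{xy}=c_x^*c_y,\qquad \tilde n_x=n_{xx}-\frac N{q+1},\qquad Q_\chi=\int\chi(x)\tilde n_x\,dx .$$
Every rotation-invariant $N$-particle state has $\langle\tilde n_x\rangle=0$.

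Fix a pole $o$. For $g\in SO(3)$ let $A_g$ be the rotated operator, and put
$$\operatorname{Av}A=\int A_g\,dg,$$
where Haar measure has mass $q+1$. Let $e_j$ be the angular momentum orbitals about $o$, and let $h$ be the projection onto states with $e_0$ and $e_1$ both occupied. By Schur's lemma, $H_0=\frac{2q-1}{q+1}\operatorname{Av}h$.

### 2.2 The Coulomb interaction by scales

Take a radial $0\le\phi\in C_c^\infty(\mathbb R^3)$ supported in the unit ball, and let $\phi_{z,s}(x)=\phi((x-z)/s)$. By scaling, as in [FL], we can normalize $\phi$ so that
$$\frac1{2|x-y|}=\int_0^\infty\frac{ds}{s^5}\int_{\mathbb R^3}\phi_{z,s}(x)\phi_{z,s}(y)\,dz .$$
Rotation-invariant one-body operators are multiples of $\mathcal N$. So, up to an affine function of $\mathcal N$, the projected Coulomb interaction is $\iint s^{-5}Q_{\phi_{z,s}}^2\,dz\,ds$.

Let $L_*$ be the least power of two that is at least $R$. For $r=2,4,\dots,L_*$, collect the scales $s\in(r/2,r]$. Only $||z|-R|\le s$ contributes, so this part equals
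$$W_r=\operatorname{Av}w_r,\qquad w_r=r^{-3}\int Q_\chi^2\,d\mu_r(\chi).\tag{1}$$
Here $\mu_r$ is a positive measure of mass $O(1)$ on bumps of scale $r$ supported within $O(r)$ of $o$. The part $s\le1$ is $W_1=\operatorname{Av}w_1$, where $w_1$ is a self-adjoint integral of products $\tilde n_x\tilde n_y$ near $o$ against a measure of mass $O(1)$.

For $s>L_*$, the function $\phi_{z,s}-\phi_{z,s}(0)$ agrees on $\mathbb S$ with $R/s$ times a bump of scale $R$. Subtracting these constants changes the interaction by $\beta(\mathcal N-N)^2$ with $\beta=O(1/R)$. Since $\int_{L_*}^\infty s^{-5}s^3R^{-2}(R/s)^2ds\lesssim R^{-3}$, what remains can be included in $W_{L_*}$. Hence
$$H_{\lambda,v}=H_0+\lambda\sum_rW_r+Q_{v(\cdot/R)}+\lambda\beta(\mathcal N-N)^2+\text{(affine in }\mathcal N).\tag{2}$$

Put $H_\rho=H_0+\lambda\sum_{r\le\rho}W_r$. Define a path $H(t)$ from $H_0$ to $H_{L_*}$ by $\dot H=\lambda W_L$ on $j<t<j+1$, where $L=2^j$. We call $L$ the *scale of* $t$. Write $E(t)$ and $\Psi_t$ for the ground energy and ground state. When $\Psi_t$ is simple, it is rotation invariant.

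Differentiating the eigenvalue equation gives the following fact.

**Transport.** Suppose $\Psi_t$ is simple and is an eigenvector of $\dot H+[H,\mathcal X]$, with $\mathcal X(t)$ anti-Hermitian. Then the eigenvalue is $\dot E$, and the flow of $\mathcal X$ carries ground states to ground states.

### 2.3 Locality and the two inputs

Define
$$\delta_y(A)=\|[A,c_y]\|+\|[A,c_y^*]\|.$$
The frame of [O2, §3.1] embeds $\mathfrak h$ isometrically in $\ell^2(\Lambda)$, where $\Lambda$ is a set of sites of bounded density on $\mathbb S$. The overlap of site $z$ with $k_y$ decays faster than any power of $|z-y|$. Operators are extended by the identity on the complementary modes.

Averaging an even operator over conjugation by the Majorana operators of a mode removes that mode from its support. The change is at most its commutators with them. So rapid decay of $\delta_y(A)$ outside a ball is equivalent to rapid approximability by lattice operators supported near that ball. The fermionic Lieb–Robinson bounds [NSY] are therefore available.

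We also need approximants with Gaussian tails. For $d\ge1$, let $\mathfrak A(x,d)$ be generated by the orbitals $e_j$ about $x$ with $j\le2d^2$. The numbers $|\langle e_j,k_y\rangle|^2$ form a binomial law with mean $|x-y|^2/2$. Hence $\sum_j|\langle e_j,k_y\rangle|\lesssim1+|x-y|^2$. Also, for $j>2d^2$, $e_j$ is an eigenvector of $\int_{|y-x|>d}|k_y\rangle\langle k_y|dy$ with eigenvalue at least $1/2$. The same averaging gives
$$\operatorname{dist}(A,\mathfrak A(x,d))\lesssim\int_{|y-x|>d}|y-x|^2\delta_y(A)\,dy.\tag{3}$$
For $A\in\mathfrak A(x,d)$ and $|y-x|\ge4d$, we have $\delta_y(A)\lesssim\|A\|e^{-c|y-x|^2}$.

**Input A** ([O1, Theorem 1.1]). For large $q$, $H_0^2\ge H_0/25$ on Fock space.

**Input B** (the relative bound of [O2]; see §1.3 there). There is $\mu>0$ such that, for large $N$, the operator
$$\Gamma=H_0+\mu(N-\mathcal N)$$
is nonnegative with kernel $\mathbb C\Omega$, and the following holds. Let $(A_z)_{z\in\Lambda}$ be uniformly bounded, neutral, self-adjoint operators with $A_z\Omega=0$. Suppose that for all $k,d$, the operator $A_z$ is within $C_k(1+d)^{-k}$ of a lattice operator supported in $B(z,d)$. Then $\pm\sum_zA_z\le C\Gamma$, where $C$ depends only on these bounds.

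One fixed decay exponent suffices in Input B. Otherwise there would be a sequence of families, the $j$th normalized in the decay norm of order $j$, whose best constants tend to infinity. Each family lives on a finite sphere, so the sequence is bounded in every decay norm. This contradicts Input B.

Grouping points by their nearest site, we obtain a fixed $l$ such that
$$A_x=A_x^*,\quad A_x\Omega=0,\quad \|A_x\|+\sup_y(1+|x-y|)^l\delta_y(A_x)\le1\quad\Longrightarrow\quad\pm\int A_x\,dx\lesssim\Gamma.\tag{4}$$
In particular $H_0\lesssim\Gamma$.

### 2.4 Filters, tame operators and words

For a Hamiltonian $H$, let $\tau_u(A)=e^{iuH}Ae^{-iuH}$. A *filter* is a map $\psi(\operatorname{ad}_H)$, where $\psi(\omega)$ is smooth and equals a constant, or a constant times $1/\omega$, near each of $\pm\infty$. It is an integral of $\tau_u$ against a kernel that decays rapidly at infinity. At $u=0$ the kernel has at worst a Dirac mass and a principal value $1/u$. These singularities cost a factor $\log(2+\|[H,A]\|/\|A\|)$ in norm. If $\psi$ vanishes at infinity, the kernel is integrable.

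Fix a real even $\psi_0\in C_c^\infty(-\gamma/2,\gamma/2)$ with $\psi_0(0)=1$. Let $\mathsf D$ and $\mathsf I$ be the filters with multipliers $\psi_0$ and $(\psi_0-1)/\omega$. Then
$$A+[H,\mathsf IA]=\mathsf DA,\qquad \mathsf I1=0,\tag{5}$$
and $\mathsf IA$ is anti-Hermitian when $A=A^*$. If $H$ has ground state $\Psi$ and gap at least $\gamma$, then $(\mathsf DA)\Psi=\langle A\rangle\Psi$. We also fix a smooth step $\psi_+$, equal to $0$ for $\omega\le\gamma/2$ and to $1$ for $\omega\ge\gamma$.

The following notions concern families of operators indexed by a scale $L$, with uniform constants.

* $A$ is *tame of order* $a\ge1$ if $\|A\|\lesssim L^a$ and $\delta_y(A)\lesssim_k|y-o|^{-k}$ for all $k$ whenever $|y-o|\ge CL^a$.
* $A$ is *negligible* if it is tame and $\|A\|=O(L^{-\infty})$.
* A tame $A$ is *localized in* $B(x,d)$ if $\delta_y(A)=O(L^{-\infty})$ for $|y-x|\ge Cd$. Here $|x-o|\lesssim L^a$, and $d$ is at least a fixed positive power of $L$.

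We use two standard facts.

**(T1)** Operators localized in balls that are far apart compared with their radii commute up to $O(L^{-\infty})$. If $A,B$ are tame of order $a$, then $[\operatorname{Av}B,A]$ is tame, with norm $\lesssim L^{2a}\|A\|\|B\|+O(L^{-\infty})$.

**(T2)** Tameness is preserved by unitary evolution for time $O(L^a)$ with generator $\operatorname{Av}B_u$, where $B_u$ is tame. It is also preserved by the filters of such a Hamiltonian. The order of the result depends only on the input orders.

Fact (T1) follows by lattice approximation. For (T2), let $D=|y-o|\ge L^{100a}$, and replace the operator and each term of the generator by lattice approximants of radius $O(D^{1/100})$. For times $O(D^{1/100})$, the finite-range Lieb–Robinson bound confines the operator to radius $O(D^{1/2})$, up to $O(D^{-\infty})$. By Duhamel's formula the discarded tails contribute $O(D^{-\infty})$. Longer times have weight $O(D^{-\infty})$ in a filter.

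A *$b$-letter* is an operator of norm at most one, localized in a ball of radius $b$. A *word* is a product of boundedly many letters, which may be far apart. A *$b$-sum of weight* $w$ is an integral of words against a measure of total variation at most $w$, plus a negligible operator. It has *radius* $d$ if all its letters are localized in $B(o,d)$.

Weights multiply under products. If $A,B$ are $b$-sums of weights $w,w'$, then
$$[\operatorname{Av}A,B]\ \text{ is a $b$-sum of weight }\lesssim b^2ww'.\tag{6}$$
Indeed, by (T1) the only rotations that matter bring a letter of one word within $O(b)$ of a letter of the other, and these have measure $O(b^2)$. In both operations the radius is at most a constant times the larger radius.

## 3. Three lemmas

**Lemma 2 (dipole conservation).** For every neutral $B$ and every bump $\chi$ of any scale $r$,
$$\|[\operatorname{Av}B,Q_\chi]\|\lesssim\int|y-o|^2\delta_y(B)\,dy.\tag{7}$$
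Suppose also that $B$ is localized in $B(o,d)$, that $d\le r\lesssim L$, and that $\chi$ is supported within $O(r)$ of $o$. Then, up to a negligible operator,
$$[\operatorname{Av}B,Q_\chi]=\frac{d^2}{r^2}\int_{|go-o|\lesssim r}[B_g,Q_{\chi_g}]\,dg,\tag{8}$$
where the $\chi_g$ are bumps of scale $d$.

*Proof.* Let $\ell_p$ be the first-order Taylor polynomial of $\chi$ at $p$ in $\mathbb R^3$. The charge of the coordinate function $x_i$ is a fixed multiple of the total angular momentum $J_i$. So $[B_g,Q_{\ell_{go}}]$ is a fixed multiple of $\sum_i\partial_i\chi(go)[B_g,J_i]$.

The commutator with $J_i$ differentiates $B_g$ along rotations about the coordinate axis $\hat x_i$. Integrating by parts in $g$ produces the factor $\sum_i(\hat x_i\times p)\cdot\nabla\partial_i\chi(p)$ at $p=go$. It vanishes because the Hessian is symmetric. Therefore
$$[\operatorname{Av}B,Q_\chi]=\int[B_g,Q_{\chi-\ell_{go}}]\,dg.$$
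Next,
$$\int|(\chi-\ell_{go})(gy)|\,dg\lesssim|y-o|^2.$$
If $|y-o|\le r$, the integrand is $O(|y-o|^2/r^2)$ on a set of measure $O(r^2)$. Otherwise the integral is $O(r^2+r|y-o|)$. Since $\|[B,\tilde n_y]\|\le\delta_y(B)$, this proves (7).

For (8), cut $\chi-\ell_{go}$ off smoothly at distance $Cd$ from $go$. The inner part is $d^2/r^2$ times a bump of scale $d$. The outer part contributes negligibly, by the estimate just made. ∎

Let $\mathsf D$ be the filter of $H_0$. By (7), $\|Q_\chi-\mathsf DQ_\chi\|\lesssim\|[H_0,Q_\chi]\|\lesssim1$. Each $\mathsf D\tilde n_x$ annihilates $\Omega$, so (4) gives
$$\pm Q_\chi\lesssim1+\Gamma\qquad\text{for every bump }\chi.\tag{9}$$

The next lemma says that $H_\rho$ behaves as if its strength per site were $\log\rho$, although its electrostatic potential can be of size $\rho$.

**Lemma 3 (propagation).** For $\rho\ge2$ and the dynamics of $H_\rho$,
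$$\|\operatorname{ad}_{H_\rho}^k n_{xy}\|\lesssim_k\big((1+|x-y|)\log\rho\big)^k,\tag{10}$$
$$\delta_y(\tau_uA)\lesssim\|A\|\,\rho^{1+C|u|}e^{-(|y-z|-4d)/\rho}\qquad\text{for }A\in\mathfrak A(z,d).\tag{11}$$

*Proof.* Write $\lambda\sum_{2\le r\le\rho}W_r=\iint J(x,p)\tilde n_x\tilde n_p\,dx\,dp$. The scale-$r$ part of $J$ has size $O(1/r)$, Lipschitz constant $O(1/r^2)$ and range $O(r)$. So $J$ is bounded, has range $O(\rho)$, and satisfies
$$\int|J(y,p)|\,dp\lesssim\rho,\qquad\int|J(x,p)-J(y,p)|\,dp\lesssim|x-y|\log\rho.\tag{12}$$
Put $\Phi_y=2\int J(y,p)\tilde n_p\,dp$. Using $[c_y,\tilde n_x]=\langle k_y,k_x\rangle c_x$ and $\int\langle k_y,k_x\rangle c_x\,dx=c_y$, we get
$$[c_y,H_\rho]=\Phi_yc_y+2\iint\big(J(x,p)-J(y,p)\big)\langle k_y,k_x\rangle\tilde n_pc_x\,dx\,dp+Y_y.\tag{13}$$
Here $Y_y$ consists of linear and cubic terms of total weight $O(1)$, with Gaussian decay about $y$.

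Apply (13) and its adjoint, and reorder using $c_x^*n_{pp'}c_y=n_{pp'}n_{xy}-\langle k_{p'},k_x\rangle n_{py}$. This gives
$$[n_{xy},H_\rho]=(\Phi_y-\Phi_x)n_{xy}+Y_{xy}.\tag{14}$$
The operator $Y_{xy}$ is an integral of terms $n_{x'y'}$ and $n_{pp'}n_{x'y'}$. By (12), the measure has total variation $O(\log\rho)$, even after multiplication by
$$\exp C\big(|x-x'|+|y-y'|+|p-p'|+\operatorname{dist}(p,\{x,y\})/\rho\big).$$
Now (10) follows by induction from (12), (14) and the Leibniz rule.

For (11), take $\|A\|=1$ and put $\xi(y)=e^{-(|y-z|-4d)_+/\rho}$. Define
$$f(u)=\sup_{x,y}\frac{\|[A,\tau_un_{xy}]\|}{(1+|x-y|)(\xi(x)+\xi(y))},\qquad f_1(u)=\sup_y\frac{\|[A,\tau_uc_y]\|}{\xi(y)}.$$
Both are $O(1)$ at $u=0$. In the equation for $[A,\tau_un_{xy}]$, the term $-i\tau_u(\Phi_y-\Phi_x)[A,\tau_un_{xy}]$ preserves the norm, because $\Phi_y-\Phi_x$ is self-adjoint. For $u\ge0$, the other terms give
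$$f(u)\le f(0)+C\log\rho\int_0^uf.$$
In the same way, (13) gives $f_1(u)\le f_1(0)+C\int_0^u(\rho f+f_1\log\rho)$. Apply Gronwall's inequality, and repeat for $A^*$ and for negative times. ∎

Taking $\lambda=0$ and $\rho=2$ gives a linear light cone for $H_0$. By (3), the filters of $H_0$ therefore enlarge radii of localization and of tameness only by constant factors.

**Lemma 4 (small vectors come from small operators).** Let $H$ be the average of a tame operator, with ground state $\Psi$ and gap at least $\gamma$. Let $B$ be tame with $\|B\Psi\|\le\zeta$, where $\zeta$ is a fixed negative power of $L$.

1. There is a tame $B'$ with $B'\Psi=B\Psi$ and $\|B'\|\le2\zeta$.
2. If $\langle B\rangle=0$, there is a tame anti-Hermitian $X$ with $(B+[H,X])\Psi=0$ and $\|X\|\lesssim\zeta$.

The orders of $B'$ and $X$ do not depend on the power in $\zeta$.

*Proof.* Choose a real smooth step $\psi$ with $\psi(\omega)+\psi(-\omega)=1$ and $\psi=0$ on $[\gamma,\infty)$. Let $Y$ be the corresponding filter of $B^*B-\langle B^*B\rangle$. Then
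$$B^*B=\langle B^*B\rangle+Y+Y^*,\qquad Y\Psi=0.$$
Put $Z=\exp(-\zeta^{-4}Y^*Y)$ and $B'=BZ$. We have $Z\Psi=\Psi$ and $\|YZ\|\le\zeta^2$, so $\|B'\|^2\le3\zeta^2$. Also $\delta_y(Z)\le\zeta^{-4}\delta_y(Y^*Y)$, and the rapid tails absorb the factor $\zeta^{-4}$.

For part 2, let $B''$ be the filter of $B'$ with multiplier $\psi_+(\omega)/\omega$, and take $X=B''^*-B''$. ∎

## 4. A relative bound for sums of words

Let $\mathfrak c(A)$ be the best constant in $|\langle\varphi,(\operatorname{Av}A)\varphi\rangle|\le\mathfrak c(A)\langle\varphi,\Gamma\varphi\rangle$. If $A=A^*$ is tame of order $a$ and $A\Omega=0$, then (4) gives
$$\mathfrak c(A)\lesssim L^{al}\|A\|+O(L^{-\infty}).\tag{15}$$
This loses a large power of the range. For sums of words, the loss is essentially a power of the letter size. The individual words need not annihilate $\Omega$.

**Lemma 5.** For each $a$ there is $M_0$ with the following property. Let $F=F^*$ and $F\Omega=0$. Suppose $F$ is a $b$-sum of weight $O(1)$ plus an error of norm $O(L^{-M_0})$, where $b\le L$ and the letters and the error are tame of order $a$. Then
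$$\mathfrak c(F)\lesssim b^{l+4}L^{1/10}.$$

*Proof.* All filters here are those of $H_0$. By (5), $F=\mathsf DF-[H_0,\mathsf IF]$.

*The first term.* Split each letter as
$$A=\langle A\rangle+A^++A^0+A^-,$$
where $A^\pm$ has multiplier $\psi_+(\pm\omega)$. The pieces are $O(\log L)$ times $b$-letters. The operators $A^-$, $(A^+)^*$, $A^0$ and $(A^0)^*$ annihilate $\Omega$.

Reorder each word with $+$ pieces on the left, $0$ pieces in the middle and $-$ pieces on the right. A commutator of two pieces is either negligible or a multiple of a single letter. In the second case the word has become shorter, and we repeat the procedure. The total weight grows by a power of $\log L$.

Products of only $+$ pieces, or of only $-$ pieces, are killed by $\mathsf D$. Every other nonconstant ordered product is a single $0$ piece or has the form $A_1^*BA_2$ with $A_1\Omega=A_2\Omega=0$. By (4) and Cauchy–Schwarz, each normalized such product has $\mathfrak c\lesssim b^l$. Applying $\mathsf D$ preserves this bound, since $\Gamma$ commutes with $H_0$.

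For the accumulated error $B$, apply (15) to the real and imaginary parts of $\mathsf DB-\langle B\rangle$. The constants cancel because $\langle F\rangle=0$. If $M_0\ge al$, we conclude that
$$\mathfrak c(\mathsf DF)\lesssim b^l(\log L)^C.$$

*The second term.* The operator $\mathsf IF$ annihilates $\Omega$, and is a $b$-sum of weight $O(1)$ plus an error of the same order as before. Put $Y_g=[h_g,\mathsf IF]$. It is self-adjoint and annihilates $\Omega$. Since $h_g$ is a projection, $Y_g=h_gY_g+Y_gh_g$.

Let $\sigma_g$ be the weight of the words of $\mathsf IF$ that have a letter within $O(b)$ of $go$, plus $(L^a+|go-o|)^{-3}$. Then $\int\sigma_g\,dg\lesssim b^2$. Define
$$F'=b^{-2}\int\sigma_g^{-1}Y_g^2\,dg.$$
By Cauchy–Schwarz and $H_0\lesssim\Gamma$,
$$\mathfrak c([H_0,\mathsf IF])\lesssim b^2\,\mathfrak c(F')^{1/2}.$$
The word part of $Y_g$ has weight $O(\sigma_g)$. So $F'$ satisfies the hypotheses on $F$, with the same $a$, with longer words, and with $M_0$ replaced by $M_0-5a$.

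*Iteration.* We have shown that $\mathfrak c(F)\lesssim b^l(\log L)^C+b^2\mathfrak c(F')^{1/2}$. Choose $j$ with $2^{-j}al<1/20$, and take $M_0=5aj+al$. Iterate the inequality $j$ times and finish with (15). This gives $\mathfrak c(F)\lesssim b^{l+4}(\log L)^CL^{1/20}$. ∎

## 5. Adding one scale

**Proposition 6.** There is an absolute constant $a$ such that the following holds for all $0<\eta<1/20$, $M$ and $C_*$, and all sufficiently large $L$. Let $t$ have scale $L$, and let $\rho$ be the largest power of two not exceeding $L^\eta$. Let $K$ be $H_\rho$ minus its ground energy, on the $N$-particle sector. Assume:

* $H(t')$ has gap at least $\gamma$ for all $t'\le t$;
* $\pm Q_\chi\le C_*(1+K)$ for every bump $\chi$.

Then there are $X=-X^*$ and $F=F^*$, tame of order $a$ and continuous in $t$, such that
$$\dot H+[H,\operatorname{Av}X]=\dot E+P+\operatorname{Av}F,\qquad P\ge0,\qquad P\Psi_t=F\Psi_t=0.\tag{16}$$
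Up to errors of norm at most $L^{-M}$, the operators $X$ and $F$ are $L^{2\eta}$-sums of radius $L^2$, with weights at most $L^{-2}$ and $L^{2\eta-1}$ respectively. Moreover,
$$\int|y-o|^2\delta_y(X)\,dy\le L^{-1/2}.\tag{17}$$
All implied constants and word lengths depend only on $\eta,M,C_*$.

*Proof.* We expand to order $m$ around $H_\rho$, whose ground state we call $\Psi$. Fix a large $m$, then a small $\epsilon>0$, and put $b=\rho^{1+2\epsilon}$.

Write $x\prec y$ if $x\lesssim\rho^{C\epsilon}y$ with $C$ depending only on $m$. We take $\epsilon$ so small that all these losses are at most $\rho^{1/2}$. Call a quantity *tiny* if it is $O(L^{-M(m)})$ with $M(m)\to\infty$ as $m\to\infty$. Square roots, and multiplication by powers of $L$ independent of $m$, preserve tininess.

**Step 1: operators on low-energy states.** Let $\Pi_c$ be the spectral projection of $K$ onto $[0,c\rho^\epsilon]$. Call a tame $A$ *soft* if for every constant $c$ there is a constant $c'$ with
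$$\|A\Pi_c\|\lesssim1,\qquad\|(1-\Pi_{c'})A\Pi_c\|=O(L^{-\infty}),$$
and the same holds for $A^*$. Softness is preserved by products, rotations and the dynamics of $H_\rho$.

Separation of spectra gives
$$\|(1-\Pi_{c+1})A\Pi_c\|\le\rho^{-k\epsilon}\|\operatorname{ad}_K^kA\|.$$
By (10), $h$ and $w_1$ are soft. By (10) and the hypothesis on charges, $\rho^{-\epsilon}Q_\chi$ is soft for every bump occurring below.

Define *soft sums* like $b$-sums, but with letters that are soft instead of having norm at most one. A sum is *good* if its letters have both properties. The rule (6) also holds for soft sums. We need three further rules.

**(a)** If $B$ is a soft sum of weight $w$, then $[Q_\chi,B]$ is a soft sum of weight $\prec w$ and comparable radius.

This follows from the Leibniz rule. The commutator of a letter with the one-body operator $Q_\chi$ is localized in a comparable ball, and is $\rho^\epsilon$ times a soft operator. For ordinary $b$-sums the same argument gives weight $\lesssim b^2w$.

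**(b)** Let $B$ be a soft sum of weight $w$ and radius $d$, and let $\chi$ be a bump from (1) of scale $r>\rho$. Then $[\operatorname{Av}B,Q_\chi]$ is a soft sum of weight $\prec\min(d,r)^2w$ and radius $\prec\max(d,r)$.

For $d\le r$, use (8) and (a). For $d>r$, the only rotations that matter bring a letter near the support of $\chi$, and these have measure $O((r+b)^2)$. For ordinary $b$-sums there is again an extra factor $b^2$.

**(c)** Let $B$ be a soft sum of weight $w$ and radius $d$. Then there is an anti-Hermitian $s$ with $\langle s\rangle=0$ and
$$Ks\Psi=-(B-\langle B\rangle)\Psi+O(L^{-\infty}),$$
such that $s$ and $[H_\rho,s]$ are good sums of weight $\prec w$ and radius $\lesssim d+b$.

To prove (c), split letters into real and imaginary parts. Replace each self-adjoint soft letter $A$ by $A\,\theta(\rho^{-\epsilon}A)$, where $\theta\in C_c^\infty$ equals one on $[-1,1]$. This operator has norm $O(\rho^\epsilon)$, and it remains localized by Fourier representation of the functional calculus. Since $\|A^k\Pi_c\|\lesssim_k1$ for every $k$, it agrees with $A$ on the range of each $\Pi_c$ up to $O(L^{-\infty})$. We obtain a good sum $\hat B$ of weight $\prec w$ with $\hat B\Psi=B\Psi+O(L^{-\infty})$.

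Let $B'$ be the $H_\rho$-filter of $\hat B$ with multiplier $\psi_+(\omega)\theta(\rho^{-2\epsilon}\omega)/\omega$, and put $s=B'^*-B'$. The required equation holds because $\hat B\Psi$ has energy $O(\rho^\epsilon)$ up to $O(L^{-\infty})$. The kernel of this filter and its derivative have $L^1$ norm $\prec1$, and times $|u|>\rho^\epsilon$ contribute negligibly. For $|u|\le\rho^\epsilon$, estimates (3) and (11) show that $\tau_u$ maps $b$-letters to $b$-letters. This proves (c).

We apply these rules to a charge. The operators $h$ and $w_d$, for $d\le\rho$, are soft sums of weight $\prec d^{-3}$ and radius $\prec d$, with $d=1$ for $h$. By (b), $[H_\rho,Q_\chi]$ is a soft sum of weight $\prec\sum_dd^{-1}\lesssim1$. Now use (c), the gap, and $\langle Q_\chi\rangle=0$. For each bump in (1) of scale $r>\rho$, we obtain a good sum $s_\chi$ of weight $\prec1$ and radius $\prec r$ with
$$(Q_\chi+s_\chi)\Psi=O(L^{-\infty}).\tag{18}$$

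**Step 2: the perturbation series.** Introduce couplings $\kappa_r\in[0,1]$ for dyadic $\rho<r\le L$, and put $H_\kappa=H_\rho+\lambda\sum\kappa_rW_r$. For a monomial $\kappa^\alpha=\kappa_{r_1}\cdots\kappa_{r_j}$, let
$$D_\alpha=\max_ir_i,\qquad\pi_\alpha=\prod_ir_i^{-1}.$$
We seek $s=\sum_{1\le|\alpha|\le m}\kappa^\alpha s_\alpha$ with anti-Hermitian coefficients, and set $S=\operatorname{Av}s$.

Let $T_0$ be the $\mathsf D$-filter, for $H_\rho$, of $\frac{2q-1}{q+1}h+\lambda\sum_{r\le\rho}w_r$. Then $\operatorname{Av}T_0=H_\rho$, and $\Psi$ is an eigenvector of $T_0$. We have the exact identity $e^{-S}H_\kappa e^S=\operatorname{Av}T$, where
$$T=T_0+\int_0^1e^{-uS}[H_\rho,s]e^{uS}\,du+\lambda\sum_r\kappa_r\,e^{-S}w_re^S.\tag{19}$$

We claim that the $s_\alpha$ can be chosen with two properties:

* $s_\alpha$ and $[H_\rho,s_\alpha]$ are good sums of weight $\prec D_\alpha^{-2}\pi_\alpha$ and radius $\prec D_\alpha$;
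* $\Psi$ is an eigenvector, up to $O(L^{-\infty})$, of every Taylor coefficient $T_\alpha$ with $|\alpha|\le m$.

We argue by induction on $|\alpha|$. Write $T_\alpha=[H_\rho,s_\alpha]+T'_\alpha$, where $T'_\alpha$ involves only lower coefficients. By (c), it suffices to show that $T'_\alpha$ acts on $\Psi$, up to $O(L^{-\infty})$, like a soft sum of the stated weight and radius. The radius bounds follow from (6), (a) and (b), so we track the weights.

The integral in (19) contributes nested commutators. Since $b^2D_\beta^{-2}D_{\beta'}^{-2}\prec\max(D_\beta,D_{\beta'})^{-2}$, rule (6) gives the required weight.

For the last term of (19), take $Q=Q_\chi$ of scale $r$ and expand
$$e^{-S}Qe^S=Q+\sum_{\beta\ne0}\kappa^\beta Z_\beta.$$
Use (b) for the innermost commutator and (6) for the others. Each commutator with $\operatorname{Av}s_{\beta'}$ contributes a factor $\prec\min(1,r^2/D_{\beta'}^2)\pi_{\beta'}$. So $Z_\beta$ is a soft sum of weight
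$$\prec\min(1,r^2/D_\beta^2)\,\pi_\beta.$$
In the square of this series, remove the bare charges using (18). Up to $O(L^{-\infty})$,
$$Z_\beta Q\Psi=-Z_\beta s_\chi\Psi,\qquad QZ_\beta\Psi=([Q,Z_\beta]-Z_\beta s_\chi)\Psi,\qquad Q^2\Psi=(s_\chi^2-[Q,s_\chi])\Psi.$$
By (a), the contribution to $\kappa^\alpha=\kappa_r\kappa^\beta$ acts like a soft sum of weight
$$\prec r^{-3}\min(1,r^2/D_\beta^2)\,\pi_\beta=D_\alpha^{-2}\pi_\alpha.$$
For $\beta=0$ the minimum is read as one. The claim follows.

**Step 3: summing the series.** The operator $s$ is a $b$-sum of weight $\prec\rho^{-3}$ and radius $\prec L$. In particular it is tame of order $2$. From here on, all orders of tameness are absolute.

By (6), each commutator with $S$ multiplies weights by a factor $\prec\rho^{-1}$. More precisely, the part of $S$ of degree $j$ in $\kappa$ gives a factor $\prec\rho^{-j}$. Taylor's formula to order $m$ therefore shows that conjugation by $e^{uS}$, $|u|\le1$, maps a $b$-sum of weight $w\le L^2$ to a $b$-sum of weight $\prec w$ plus a tiny error.

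Apply this to (19), noting that $w_r$ is a $b$-sum of weight $O(r)$ in the letters $\tilde n_x$. The terms of degree greater than $m$ and the integral remainders are tiny. So are their first derivatives in $\kappa$, since differentiating an exponential costs a fixed power of $L$ by (T1) and (T2). Thus $\Psi$ is an eigenvector of $T$, and of each $\partial T/\partial\kappa_r$, up to a tiny error.

Now let $\kappa$ follow the path $H(t')$ from $H_\rho$ to $H(t)$, and put
$$\Psi'=e^S\Psi,\qquad X^0=\int_0^1e^{uS}\dot s\,e^{-uS}du,\qquad f=e^S\dot Te^{-S}.$$
Then
$$\dot\Psi'=(\operatorname{Av}X^0)\Psi',\qquad H=\operatorname{Av}(e^STe^{-S}),\qquad\dot H+[H,\operatorname{Av}X^0]=\operatorname{Av}f.\tag{20}$$
The rotation-invariant vector $\Psi'$ is an eigenvector of $e^STe^{-S}$ and of $f$, up to tiny errors.

**Step 4: comparison with the true ground state.** We show that, for every $O$ that is tame of order independent of $m$,
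$$\langle\Psi_t,O\Psi_t\rangle-\langle\Psi'_t,O\Psi'_t\rangle\quad\text{is tiny.}\tag{21}$$

Suppose $B$ is tame, Hermitian or anti-Hermitian, and has $\Psi'$ as an eigenvector up to a tiny error. Then $\langle\Psi',[\operatorname{Av}B,O]\Psi'\rangle$ is tiny. Indeed, each rotation contributes a tiny amount, and the rotations outside a set of polynomially bounded measure contribute negligibly.

Apply this observation to the second identity in (20). It shows that expectations of tame operators in $\Psi'$ change by a tiny amount under the dynamics of $H$ for times $|u|\le L$. Applying this to $(f-\langle f\rangle_{\Psi'})^2$, we see that $\tau_u(f-\langle f\rangle_{\Psi'})\Psi'$ is tiny. Hence $(\mathsf If)\Psi'$ is tiny, where $\mathsf I$ is the filter of $H$.

By (5) and (20),
$$\dot H+[H,\operatorname{Av}(X^0+\mathsf If)]=\operatorname{Av}\mathsf Df.$$
By the assumed gap, the flow of $\operatorname{Av}(X^0+\mathsf If)$ therefore transports the true ground state.

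Let $O_{t'}$ be $O$ transported from $t$ back to $t'$ by this flow. It is tame by (T2), and its expectation in $\Psi_{t'}$ is constant. The derivative of its expectation in $\Psi'_{t'}$ is the expectation of $[\operatorname{Av}\mathsf If,O_{t'}]$, which is tiny by the observation. The two states coincide at $\kappa=0$, and the path has length $O(\log L)$. This proves (21).

**Step 5: completing the square.** At time $t$, the dot is $\partial/\partial\kappa_L$. By Step 2, $\dot s$ and $[H_\rho,\dot s]$ have weight $\prec L^{-3}$. By Step 3, the following hold up to tiny errors:

* $X^0$ is a $b$-sum of weight $\prec L^{-3}$ and radius $\prec L$;
* $f-\lambda w_L$ is a $b$-sum of weight $\prec\rho^2L^{-2}$.

The second weight comes from commuting $\operatorname{Av}\dot s$ with $\sum\kappa_rw_r$, which has weight $O(L)$.

For the bumps $\chi$ in $w_L$, put
$$A_\chi=e^S(Q_\chi+s_\chi)e^{-S}.$$
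By the version of (b) for ordinary sums, $A_\chi-Q_\chi$ is a $b$-sum of weight $\prec\rho$, up to a tiny error. By (18) and (21), $A_\chi\Psi_t$ is tiny. Using Lemma 4, subtract a tiny operator to obtain $A'_\chi$ with $A'_\chi\Psi_t=0$ exactly. Set
$$p=\lambda L^{-3}\int A_\chi'^*A'_\chi\,d\mu_L(\chi),\qquad P=\operatorname{Av}p.$$
Then $P\Psi_t=0$, and $P\ge0$ because $\lambda\ge0$.

Since $Q_\chi$ has weight $O(L^2)$, the operator
$$F^0=f-p-\langle\Psi_t,f\Psi_t\rangle$$
is a $b$-sum of weight $\prec\rho/L$, up to a tiny error. By (21), $F^0\Psi_t$ is tiny. Lemma 4 gives a tiny anti-Hermitian $X^1$ with $(F^0+[H,X^1])\Psi_t=0$. By (T1), $[H,X^1]$ is also tiny.

Take $X=X^0+X^1$ and $F=F^0+[H,X^1]$. Then (20) gives (16). The stated weights and errors follow by taking $m$ and then $L$ large. The integral in (17) is $\prec L^{-3}L^2b^2$ plus a tiny term, which proves (17). Finally, the $s_\alpha$ and $s_\chi$ do not depend on $t$, and the other operators are given by formulas continuous in $t$. ∎

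## 6. Proof of Theorem 1

We first prove an operator inequality on the whole Fock space.

**Theorem 7.** For $\lambda_0$ small, $N$ large and $0\le\lambda\le\lambda_0$, there are rotation-invariant neutral unitaries $U(t)$ such that $U(t)\Omega$ is the ground state of $H(t)$ and
$$U^*(H-E)U\ge H_0-\tfrac1{20}\Gamma,\qquad\pm U^*Q_\chi U\lesssim1+\Gamma\quad\text{for every bump }\chi.\tag{22}$$

*Proof.* Let $[0,t_*]$ be the largest initial interval on which the gap is at least $\gamma=1/50$. On this interval we construct, scale by scale, operators $X(t),F(t)$ satisfying (16) and (17). We solve $\dot U=(\operatorname{Av}X)U$ with $U(0)=1$. Then $U\Omega$ is the ground state, $U^*FU$ annihilates $\Omega$, and
$$\frac d{dt}\,U^*(H-E)U\ \ge\ \operatorname{Av}(U^*FU)\ \ge\ -\mathfrak c(U^*FU)\,\Gamma.\tag{23}$$
We will keep $\int\mathfrak c(U^*FU)\,dt\le1/20$, which gives the first part of (22).

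By (7) and (17), $\|U^*Q_\chi U-Q_\chi\|\lesssim\sum_LL^{-1/2}\lesssim1$, the sum being over dyadic $L$. With (9), this gives the second part of (22). On the $N$-particle sector $\Gamma=H_0$. So (22) at earlier scales supplies the charge hypothesis of Proposition 6, with an absolute constant $C_*$.

Let $a$ be the absolute order in Proposition 6, enlarged to cover the filters of $w_L$. By (T2), conjugation by $U$ maps operators of order $a$ to operators of an absolute order $a'$. Fix $\eta<1/20$ with
$$2\eta+4a'(l+4)\eta<2/5.\tag{24}$$
Let $M_0$ be given by Lemma 5 for the order $a'$. We will choose $M$, then a threshold $L_0$, then $\lambda_0$.

*Scales $L<L_0$.* Take
$$X=\lambda\,\mathsf Iw_L,\qquad F=\lambda(\mathsf Dw_L-\langle w_L\rangle),\qquad P=0.$$
Then (16) holds by (5). The operators $X/\lambda$ and $F/\lambda$ are tame with absolute constants. For $\lambda_0$ small in terms of $L_0$ and $M$, we have $\|X\|\le L^{-M}$ and (17). By (15), we can also make these scales contribute at most $1/40$ to $\int\mathfrak c(U^*FU)\,dt$.

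*Scales $L\ge L_0$.* Take $X,F$ from Proposition 6, and put $b=L^{2\eta}$. Factor $U=U_>U_<$, where $U_<$ contains the scales at most $b^2$.

At each scale $r>b^2$, the generator $X$ is a $b$-sum of weight at most $r^{-2}$, plus an error of norm at most $r^{-M}$ that is tame at scale $r$. Given a word $B$, expand $U_>^*BU_>$ in its Dyson series to order $j$, keeping only the word parts of the generators. By (6), each order gains a factor
$$O\Big(b^2\sum_{r>b^2}r^{-2}\Big)=O(b^{-2}).$$
The truncated series is therefore a $b$-sum of weight $O(1)$. Inserting it into the exact Heisenberg equation and using unitarity bounds its error by
$$C_j\Big(b^{-2j}+\sum_{r>b^2}r^{2a-M}\Big)+O(L^{-\infty}).$$
Choose $j$ and $M\ge M_0+1$ so that this is $O(L^{-M_0})$.

Next apply (T2) at scale $b^2$, about the centre of each letter. Conjugation by $U_<$ maps $b$-letters to $b^{2a'}$-letters, and hence words to words. So $L^{1-2\eta}U^*FU$ satisfies the hypotheses of Lemma 5 with letter radius $L^{4a'\eta}$. By (24),
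$$\mathfrak c(U^*FU)\le CL^{-1+2\eta+4a'(l+4)\eta+1/10}\le L^{-1/2}$$
for large $L$. The constant $C$ does not depend on $L_0$ or $\lambda_0$. Choose $L_0$ so that this bound and Proposition 6 apply for $L\ge L_0$, and so that $\sum_{L\ge L_0}L^{-1/2}\le1/40$.

This completes the induction and proves (22) on $[0,t_*]$. By Input A, the gap at $t_*$ is at least $\frac{19}{20}\cdot\frac1{25}>\gamma$. By continuity, $t_*$ is the end of the path. ∎

*Proof of Theorem 1.* Take $H,E,U$ at the end of the path. On $\mathbb S$, the function $v(\cdot/R)$ is $O(\varepsilon_0)$ times a bump of scale $R$. For small $\varepsilon_0$, (22) gives
$$\widetilde H:=U^*\big(H+Q_{v(\cdot/R)}-E\big)U\ \ge\ \tfrac9{10}H_0+\tfrac\mu{10}(\mathcal N-N)-C\varepsilon_0.\tag{25}$$
By rotation invariance, $\langle\Omega,\widetilde H\Omega\rangle=0$. So the lowest $N$-particle eigenvalue of $\widetilde H$ is at most zero.

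By Input A and min–max, the second $N$-particle eigenvalue is at least $9/250-C\varepsilon_0$. Since $9/250>1/30$, part 1 follows from (2).

On $N+1$ particles $H_0\ge1/25$, and on $N-1$ particles $H_0\ge0$. Terms affine in $\mathcal N$ cancel in a second difference. So (2) and (25) bound the charge gap below by $9/250-2C\varepsilon_0-O(1/R)$. This proves part 2.

Finally, (25) shows that the $N$-particle ground state of $\widetilde H$ has $\langle\Gamma\rangle=\langle H_0\rangle\lesssim\varepsilon_0$. The second inequality in (22) then gives $|\langle Q_\chi\rangle|\lesssim1$ in the ground state of $H_{\lambda,v}$. This is part 3. ∎
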